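\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Aut}{Aut}

\title{Groups Without Large Abelian Subgroups\\ Are Almost of Class Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Tur\'an problem for alternating bilinear maps arose from an old question: how large an abelian subgroup must a group of order $p^n$ contain? Bilinear maps describe only groups of class $2$. We show that, up to lower-order terms, they govern the question for all $p$-groups.

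We prove that a finite $p$-group whose abelian subgroups have order at most $p^k$ has a subgroup of class at most $2$ and index $p^{O(k\log^6k)}$. It follows that every group of order $p^n$ has an abelian subgroup of order $p^{(2-o(1))\sqrt n}$, improving the classical constant $\sqrt2$. Both statements extend to arbitrary finite groups. We also deduce that every $n$-dimensional complex Lie algebra has an abelian subalgebra of dimension $(1-o(1))\sqrt{8n}$, which is asymptotically best possible.
\end{abstract}

\section{Introduction}

We prove a structure theorem for finite groups in which all abelian subgroups are small.

For a finite group $G$, let $a(G)$ be the largest order of an abelian subgroup. Logarithms are to base $2$ unless a base is shown, and all implied constants are absolute.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $p$ be a prime, $k\ge2$ an integer, and $G$ a finite $p$-group with $a(G)\le p^k$. Then $G$ has a subgroup $P$ of index at most $p^{Ck\log^6k}$ such that $P/Z(P)$ is elementary abelian. If $p$ is odd, $P$ can be taken to have exponent dividing $p$.
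\end{theorem}

Such a group $G$ can have order $p^{\Theta(k^2)}$, and on that scale the index of $P$ is negligible. This has the following consequences.

\begin{theorem}\label{thm:app}\leavevmode
\begin{enumerate}
\item[(a)] Every group of order $p^n$, $n\geq2$, has an abelian subgroup of order at least $p^{2\sqrt n-O(\log^6n)}$.
\item[(b)] Let $a\geq 4$. Every finite group $G$ with $a(G)\le a$ has a nilpotent subgroup of class at most $2$ and index at most $a^{O((\log\log a)^7)}$. Every group of order $N\geq4$ has an abelian subgroup of order at least $2^{2\sqrt{\log N}-O((\log\log N)^7)}$.
\item[(c)] Every complex Lie algebra of dimension $n\geq2$ has an abelian subalgebra of dimension at least $\sqrt{8n}-O(\log^6n)$. The constant $8$ is best possible.
\end{enumerate}
\end{theorem}

Section~\ref{sec:prel} collects background, Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} deduces Theorem~\ref{thm:app}. The classification of finite simple groups is used only for part (b).

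The classical bound of Miller and Burnside gives an abelian subgroup of order about $p^{\sqrt{2n}}$ in every group of order $p^n$; see \cite{Bur}, \cite[III.7.3]{Hup}. To our knowledge, its leading constant had not been improved. After examples of Alperin \cite{Alp}, Ol'shanskii \cite{Ols} used random alternating forms to obtain groups with $a(G)\le p^{\sqrt{8n}+O(1)}$. Eberhard and Sabatini \cite{EbS} recently recalled the problem among old open questions on $p$-groups. For arbitrary finite groups it was studied by Erd\H{o}s and Straus \cite{ErS}, and Pyber \cite{Pyb} proved the bound $2^{\varepsilon\sqrt{\log N}}$ for some $\varepsilon>0$. Sabatini \cite{Sab} found subgroups of class at most $2$ and order $N^{\Omega(1/\log\log N)}$. For complex Lie algebras, Milentyeva placed the answer between about $\sqrt{2n}$ and $\sqrt{8n}$ \cite{Mil1}, and settled the case of class $2$ \cite{Mil2}.

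In class $2$ these are questions about totally-isotropic spaces of alternating bilinear maps. Buhler, Gupta, and Harris \cite{BGH} answered the bilinear question over algebraically closed fields. Qiao \cite{Qiao} identified it as a Tur\'an problem and proved a Ramsey counterpart, and the multilinear versions were treated in \cite{CY,CXY}. Theorem~\ref{thm:main} carries such bilinear results back to groups of arbitrary class. We do not determine the optimal constant in Theorem~\ref{thm:app}(a), which lies between $2$ and $\sqrt8$. We show that determining it is equivalent to the Tur\'an problem over $\F_p$; see Corollary~\ref{cor:equiv} and Section~\ref{sec:disc}.

Several ingredients of the proof come from earlier work. Step 1 uses the standard Clifford reduction, as in Kirillov's orbit method, and a theorem of Isaacs and Passman. Step 2 uses a maximal-rank argument in the style of Flanders \cite{Fla}, in a halving form like that in \cite{HS}, and a lattice argument in the style of Chermak and Delgado. Lemma~\ref{lem:quad} is related to a theorem of Halasi, Podoski, Pyber, and Szab\'o on zero subalgebras of commutative matrix algebras \cite{HPPS}. The subgroup in Lemma~\ref{lem:nilp} is borrowed from the monodromy weight filtration. Step 4 uses an observation of Thompson \cite{Tho}.

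\section{Preliminaries}\label{sec:prel}

\subsection{Some notation}
For finite $p$-groups $Y\le X$, put $\ell(X)=\log_p|X|$ and $\ell(X:Y)=\ell(X)-\ell(Y)$. We write $\gamma_i(X)$, $Z_i(X)$, and $X^{(i)}$ for the lower central, upper central, and derived series. The largest degree of an irreducible complex character of $X$ is $b(X)$. For a homomorphism $f$ of finite abelian $p$-groups, put $\rk f=\ell(\im f)$.

\subsection{Finite $p$-groups}
We use the following known facts about a finite $p$-group $X$.
\begin{enumerate}
\item[(F1)] If $a(X)\le p^k$, then $\ell(X)\le k(k+1)/2$ \cite[III.7.3]{Hup}.
\item[(F2)] $[\gamma_i(X),Z_i(X)]=1$ and $X^{(i)}\le\gamma_{2^i}(X)$ \cite[III.2]{Hup}.
\item[(F3)] (Isaacs--Passman.) $X$ has an abelian subgroup of index at most $b(X)^4$ \cite[Theorem 12.26]{IsC}.
\item[(F4)] (Chermak--Delgado.) If $X$ has an abelian subgroup of index $m$, then it has a characteristic abelian subgroup of index at most $m^2$ \cite[Theorem 1.41]{IsF}.
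\item[(F5)] (Thompson.) $X$ has a subgroup $P$ of class at most $2$ with $|P:P'|\ge|X:X'|$ \cite{Tho}, \cite[Lemma 2]{Sab}.
\end{enumerate}

\subsection{Alternating bilinear maps}
Let $\phi:\F^d\times\F^d\to\F^m$ be alternating and bilinear. A subspace $W$ is \emph{totally isotropic} if $\phi(W,W)=0$. Let $\alpha(\phi)$ be the largest dimension of such a subspace, and let $\alpha_\F(d,m)$ be the minimum of $\alpha(\phi)$ over all $\phi$. A maximal totally-isotropic space equals its own orthogonal space, so
\begin{equation}\label{eq:greedy}
d\le(m+1)\,\alpha_\F(d,m).
\end{equation}
The main theorem of \cite{BGH} gives
\begin{equation}\label{eq:bgh}
\alpha_\C(d,m)=\Big\lfloor\frac{2d+m}{m+2}\Big\rfloor\qquad(m\ge2).
\end{equation}

\subsection{Homomorphisms of abelian groups}

\begin{lemma}\label{lem:half}
Let $f,g:X\to Y$ be homomorphisms of finite abelian $p$-groups, with $\rk g\le\rk f$ and $\rk(f+g)\le\rk f$. Then the map $\bar g:\ker f\to Y/\im f$ induced by $g$ has $\rk\bar g\le\frac12\rk f$.
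\end{lemma}
\begin{proof}
Put $X_0=g^{-1}(\im f)=(f+g)^{-1}(\im f)$ and $X_1=X_0+\ker f$. Then $\rk\bar g=\ell(X_1:X_0)$. As $X_0$ contains the kernels of $g$ and $f+g$,
\begin{align*}
2\rk f\ge\rk g+\rk(f+g)&=2\ell(X:X_0)+\rk g|_{X_0}+\rk(f+g)|_{X_0}\\
&\ge2\ell(X:X_0)+\rk f|_{X_0}\\
&=2\rk\bar g+2\ell(X:X_1)+\ell(X_1:\ker f)\ \ge\ 2\rk\bar g+\rk f.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:nilp}
Let $x$ be a nilpotent endomorphism of a finite abelian $p$-group $W$, and let $I=\sum_{j\ge1}(x^jW\cap\ker x^j)$. Then $\rk x\le2\ell(I)$.
\end{lemma}
\begin{proof}
Put $w_i=\rk x^i$. The numbers $d_i=w_i-w_{i+1}=\ell(x^iW\cap\ker x)$ are non-increasing. The group $(I\cap\ker x^j)/(I\cap\ker x^{j-1})$ contains a copy of $(x^jW\cap\ker x^j)/(x^jW\cap\ker x^{j-1})$. The latter has length $(w_j-w_{2j})-(w_j-w_{2j-1})=d_{2j-1}$. Hence $\ell(I)\ge d_1+d_3+\cdots\ge\frac12\sum_{i\geq1}d_i=\frac12w_1$.
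\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout this section, $G$ is a finite $p$-group with $a(G)\le p^k$, and $\lambda=\log k\geq1$. By (F1), $\ell(G)\le k^2$.

\subsection{Proof outline}
We pass repeatedly to subgroups of small index, in order to lower the derived length. There are four steps.
\begin{description}
\item[Step 1] Given a small normal subgroup $D$, we pass to a subgroup that meets $D$ in an abelian group. By the same method, if $[M,B]$ is small, we can make $M'\cap B$ small.
\item[Step 2] We study an abelian group acting on an abelian $p$-group. If all products $(g_1-1)\cdots(g_4-1)$ have small rank, then the module has a short canonical series whose factors are small or have trivial action.
\item[Step 3] The bound on $a(G)$ forces these products to have small rank. Applying Step 1 along the resulting series reduces derived length $3$ to derived length $2$.
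\item[Step 4] We apply Step 3 along the derived series of $G$. This gives a metabelian subgroup, inside which we find $P$.
\end{description}

\subsection{Step 1}

\begin{lemma}\label{lem:cliff}
Let $Y\le D$ be normal subgroups of a finite $p$-group $H$, with $Y$ abelian. Let $\cW$ be a non-zero finite-dimensional $\C H$-module. Then there are a subgroup $H^*\ge Y$ with $\ell(H:H^*)\le\ell(D)$, and a non-zero $H^*$-invariant subspace of $\cW$ on which $H^*\cap D$ acts by scalars.
\end{lemma}
\begin{proof}
Take normal subgroups $1=D_0<\dots<D_d=D$ of $H$, with successive indices $p$, one of which is $Y$. Start with $H_0=H$ and $\cW_0=\cW$.

Suppose that $H_i\ge Y$ preserves $\cW_i\neq0$ and that $H_i\cap D_i$ acts on $\cW_i$ by scalars. The group $H_i\cap D_{i+1}$ is generated by $H_i\cap D_i$ and an element $x$ with $x^p\in H_i\cap D_i$. So it has at most $p$ weight spaces in $\cW_i$, and $H_i$ permutes them. Let $\cW_{i+1}$ be one of them, and let $H_{i+1}$ be its stabiliser in $H_i$. Then $|H_i:H_{i+1}|\le p$. Either $D_{i+1}\le Y$, and $Y$ commutes with $D_{i+1}$, or $Y\le D_i$, and $Y$ acts by scalars. In both cases $Y\le H_{i+1}$. Take $H^*=H_d$.
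\end{proof}

We measure progress by a suitable choice of $\cW$.

\begin{observation}\label{obs:deg}
Let $R\trianglelefteq H$, and let $\cW$ be an irreducible $\C H$-module lying over an irreducible character of $R$ of degree $b(R)$. If $R_1\le R$ has a common eigenvector in $\cW$, then $|R:R_1|\ge b(R)$.
\end{observation}
\begin{proof}
The eigenvector generates an $R$-submodule of dimension at most $|R:R_1|$. By Clifford's theorem, every irreducible $R$-submodule of $\cW$ has dimension $b(R)$.
\end{proof}

\begin{lemma}\label{lem:ab}
Let $D\trianglelefteq H\le G$. Then there is $H^*\le H$ such that $H^*\cap D$ is abelian and $\ell(H:H^*)=O(\lambda\,\ell(D))$.
\end{lemma}
\begin{proof}
Among the abelian subgroups of $D$ that are normal in $H$, let $Y$ be a largest one. Put $\sigma(H,D)=\ell(D:Y)$. By (F3) and (F4), $\sigma(H,D)\le8\log_pb(D)$.

Choose $\cW$ as in Observation~\ref{obs:deg} with $R=D$. Let $H_1$ be the subgroup given by Lemma~\ref{lem:cliff}, and put $D_1=H_1\cap D$. Then $Y\le D_1$ and $|D:D_1|\ge b(D)$. Hence $\sigma(H_1,D_1)\le\frac78\sigma(H,D)$. Now repeat with $(H_1,D_1)$. The integer $\sigma$ is initially at most $k^2$, so it reaches $0$ in $O(\lambda)$ rounds. Each round passes to a subgroup of index at most $|D|$.
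\end{proof}

\begin{lemma}\label{lem:layer}
Let $M,B,D$ be normal subgroups of $H\le G$ with $[M,B]\le D$. Then there is $H^*\le H$ such that
\[
\ell\big((M\cap H^*)'\cap B\big)\le k\qquad\text{and}\qquad\ell(H:H^*)=O(\lambda\,\ell(D)).
\]
\end{lemma}
\begin{proof}
Put $R=M'\cap B$, and choose $\cW$ as in Observation~\ref{obs:deg}. Lemma~\ref{lem:cliff}, applied to $D$ with $Y=1$, gives a subgroup $H_1$ and a subspace $\cW_1$. Let $M_1,B_1,D_1$ be the intersections of $M,B,D$ with $H_1$.

The group $[M_1,B_1]\le D_1$ acts on $\cW_1$ by scalars. By the three subgroups lemma, $[M_1',B_1]$ acts trivially on $\cW_1$. So $R_1=M_1'\cap B_1$ acts on $\cW_1$ by commuting operators, and has a common eigenvector. Observation~\ref{obs:deg} and (F3) give
\[
\ell(R:R_1)\ge\log_pb(R)\ge\tfrac14(\ell(R)-k).
\]
That is, $\ell(R_1)-k\le\frac34(\ell(R)-k)$. The groups $H_1,M_1,B_1,D_1$ again satisfy the hypotheses, and $O(\lambda)$ rounds finish the proof.
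\end{proof}

\subsection{Step 2}
Modules are written additively.

\begin{lemma}\label{lem:quad}
Let an abelian group $K$ act on an abelian $p$-group $U$ with $\ell(U)\le k$. Then there are $u_1,\dots,u_j\in U$, $j=O(\lambda)$, such that $(h-1)(g-1)U=0$ whenever $g,h\in K$ fix every $u_i$.
\end{lemma}
\begin{proof}
Let $J\le\mathrm{End}(U)$ be the additive group generated by the maps $g-1$, $g\in K$. Start with $X_0=J$ and $U_0=0$. Given $X_i\le J$ and $U_i\le U$, consider the maps
\[
f_u:X_i\to U/U_i,\quad x\mapsto xu+U_i\qquad(u\in U).
\]
They form an additive group. Choose $u_{i+1}$ so that $f_{u_{i+1}}$ has the largest rank. Put $X_{i+1}=\ker f_{u_{i+1}}$ and $U_{i+1}=U_i+X_iu_{i+1}$.

By Lemma~\ref{lem:half}, the largest rank at least halves in each round. So for some $j=O(\lambda)$ we have $X_jU\subseteq U_j\subseteq\sum_iJu_i$. If $g$ fixes every $u_i$, then $g-1\in X_j$. If $h$ fixes every $u_i$, then $h-1$ annihilates $\sum_iJu_i$, because $K$ is abelian.
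\end{proof}

\begin{lemma}\label{lem:series}
Let a group $H$ act on an abelian $p$-group $V$ with $\ell(V)\le k^2$. Let $M\trianglelefteq H$ act through an abelian group, and suppose that $\rk\big((g_1-1)\cdots(g_4-1)\big)\le r$ for all $g_1,\dots,g_4\in M$. Then for some $L=O(\lambda^4)$ there are $H$-invariant subgroups
\begin{equation}\label{eq:chain}
V=A_0\ge B_0\ge A_1\ge B_1\ge\dots\ge A_L\ge B_L=0,\qquad[M,B_i]\le A_{i+1}\quad(i<L),
\end{equation}
with $\sum_i\ell(A_i:B_i)\le Lr$.
\end{lemma}
\begin{proof}
We first consider only the action of $M$. Let $W$ be any subquotient of the $M$-module $V$. Choose $g\in M$ so that $f=g-1$ has the largest rank on $W$. By commutativity,
\[
W\ge\ker f\ge\ker f\cap fW\ge0
\]
is a series of submodules, and its top and bottom factors are isomorphic to submodules of $fW$. For $h\in M$, both $1-h$ and $f+(1-h)=h(h^{-1}g-1)$ have rank at most $\rk f$. By Lemma~\ref{lem:half}, $h-1$ has rank at most $\frac12\rk f$ on the middle factor.

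Repeat this on the middle factor until $M$ acts trivially on it. We obtain a series of $W$ with at most $c\lambda$ factors, for an absolute constant $c$. Each factor has trivial action, or is a subquotient of $(g-1)W$ for some $g\in M$.

Suppose that all products of $s$ maps $g-1$ have rank at most $r$ on $W$. Then all products of $s-1$ such maps have rank at most $r$ on every subquotient of every $(g-1)W$. For $s=0$ the condition says $\ell(W)\le r$. By induction on $s$, the module $V$ therefore has a series $V=V_0\ge\dots\ge V_L=0$, $L\le(c\lambda)^4$, in which each factor has trivial action or length at most $r$.

Call $\sum_i\ell(A_i:B_i)$ the \emph{cost} of a chain of subgroups satisfying \eqref{eq:chain}. Put $A_i=V_i$ and $B_L=0$. For $i<L$, put $B_i=V_i$ if $M$ acts trivially on $V_i/V_{i+1}$, and $B_i=V_{i+1}$ otherwise. This chain has cost at most $Lr$.

It remains to obtain $H$-invariance. Keep $L$ fixed. The termwise sum and the termwise intersection of two chains again satisfy \eqref{eq:chain}. Their two costs have the same total as the original two, since $\ell(X+Y)+\ell(X\cap Y)=\ell(X)+\ell(Y)$. Hence the termwise sum of all chains of minimum cost has minimum cost. As $H$ normalises $M$, it permutes these chains and so preserves their sum.
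\end{proof}

\subsection{Step 3}
The next lemma supplies the rank hypothesis of Lemma~\ref{lem:series}.

\begin{lemma}\label{lem:rank}
Let $U\le N$ be normal subgroups of $M\le G$. Suppose that $M/N$ and $V=N/U$ are abelian, and that $U\le Z_4(M)$. Then for all $g_1,\dots,g_4\in M$, the map $(g_1-1)\cdots(g_4-1)$ has rank at most $264k$ on $V$.
\end{lemma}
\begin{proof}
For $N\le X\le M$, let $J$ be the augmentation ideal of $\Z[X/N]$, and set
\[
I_X=\sum_{j\ge1}\big(J^{j+3}V\cap\{v\in V:J^jv=0\}\big).
\]
An element of the $j$th summand has a representative in $N\cap\gamma_{j+4}(X)$. This representative also lies in $Z_{j+4}(X)$, because $U\le Z_4(X)$. By (F2), the subgroups $\gamma_i(X)\cap Z_i(X)$, $i\ge1$, together generate an abelian group. Therefore $\ell(I_X)\le k$.

First take $X=\langle N,g\rangle$ for $g\in M$, and put $x=g-1$. Lemma~\ref{lem:nilp}, applied to $W=x^3V$, gives $\ell(x^4V)\le2\ell(I_X)\le2k$.

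Next take $X=\langle N,g_1,\dots,g_4\rangle$. Put $x_i=g_i-1$, $Y=x_1x_2x_3x_4V$, and $Y_0=Y\cap\bigcap_i\ker x_i^4$. By the previous paragraph, $\ell(Y:Y_0)\le8k$. If an endomorphism $x$ of $W$ has $x^4=0$, then $\ell(W)\le4\ell(\ker x)$. Applying this in turn to the commuting maps $x_1,\dots,x_4$ gives
\[
\ell(Y_0)\le4^4\,\ell\Big(Y\cap\bigcap_i\ker x_i\Big).
\]
The group on the right lies in the summand $j=1$ of $I_X$. Thus $\ell(Y)\le8k+256k$.
\end{proof}

\begin{proposition}\label{prop:three}
Let $M\trianglelefteq H\le G$ with $M'''=1$. Then there is $H^*\le H$ such that $M\cap H^*$ is metabelian and $\ell(H:H^*)=O(k\lambda^5)$.
\end{proposition}
\begin{proof}
Put $U=M''$. This group is abelian, so $\ell(U)\le k$.

Apply Lemma~\ref{lem:quad} to the action of $M'/U$ on $U$. Let $H_1$ be the centraliser in $H$ of the resulting elements. Then $U\le H_1$ and $\ell(H:H_1)=O(k\lambda)$. Put $N=M'\cap H_1$ and $U_1=[U,N]$. Both are normal in $H_1$, and $N$ acts trivially on $U_1\oplus U/U_1$.

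Apply Lemma~\ref{lem:quad} again, to the action of the abelian group $(M\cap H_1)/N$ on $U_1\oplus U/U_1$. Let $H_2\le H_1$ be the subgroup fixing the resulting elements, and put $M_2=M\cap H_2$. Then $\ell(H:H_2)=O(k\lambda)$ and $U\le N\le M_2$. Moreover $[U,M_2,M_2]\le U_1$ and $[U_1,M_2,M_2]=1$, so $U\le Z_4(M_2)$.

Lemmas~\ref{lem:rank} and~\ref{lem:series} now apply to $V=N/U$. Taking preimages, we get normal subgroups of $H_2$,
\[
N=A_0\ge B_0\ge\dots\ge A_L\ge B_L=U,\qquad[M_2,B_i]\le A_{i+1},
\]
where $L=O(\lambda^4)$, and the numbers $c_i=\ell(A_i:B_i)$ have sum $O(k\lambda^4)$.

We construct subgroups $H_2=K_L\ge K_{L-1}\ge\dots\ge K_0$ with
\[
\ell\big((M\cap K_i)'\cap B_i\big)\le k.
\]
This holds for $i=L$, since $B_L=U$. Given $K_i$ with $i\ge1$, put $D_i=(M\cap K_i)'\cap A_i$. Then $D_i\trianglelefteq K_i$, $\ell(D_i)\le k+c_i$, and $[M\cap K_i,B_{i-1}\cap K_i]\le D_i$. Lemma~\ref{lem:layer} gives $K_{i-1}$ with $\ell(K_i:K_{i-1})=O(\lambda(k+c_i))$. Summing, $\ell(H_2:K_0)=O(k\lambda^5)$.

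Finally, $D=(M\cap K_0)'$ lies in $A_0$, so $\ell(D)\le k+c_0=O(k\lambda^4)$. Lemma~\ref{lem:ab} gives $H^*\le K_0$ with $\ell(K_0:H^*)=O(k\lambda^5)$ and $H^*\cap D$ abelian. As $(M\cap H^*)'\le H^*\cap D$, we are done.
\end{proof}

\subsection{Step 4}
By (F2), $G^{(d)}=1$ for some $d=O(\lambda)$. Suppose that $H\le G$, $i\geq1$, and $H\cap G^{(i)}$ is metabelian. Then $M=H\cap G^{(i-1)}$ is normal in $H$ and $M'''=1$. So Proposition~\ref{prop:three} gives $H^*\le H$ with $H^*\cap G^{(i-1)}$ metabelian. Starting with $H=G$ and $i=d$, we reach a metabelian subgroup $H$ with $\ell(G:H)=O(k\lambda^6)$.

Since $H'$ is abelian, $\ell(H')\le k$. By (F5), $H$ has a subgroup $P_0$ of class at most $2$ with $\ell(H:P_0)\le k$.

Commutation is an alternating biadditive map on $V=P_0/Z(P_0)$. It vanishes on $I=\sum_{j\ge1}(p^jV\cap\ker p^j)$: if $i\le j$ and $p^iw=0$, then $[p^jv,w]=[v,p^jw]$ is trivial. So $\ell(I)\le k$, and Lemma~\ref{lem:nilp} gives $\ell(pV)\le2k$. Let $P\le P_0$ be the preimage of $\{v\in V:pv=0\}$. Then $\ell(P_0:P)\le2k$, and $P/Z(P)$ is elementary abelian.

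It follows that $P'$ is elementary abelian too. For odd $p$, the map $x\mapsto x^p$ is therefore a homomorphism $P\to Z(P)$. We replace $P$ by its kernel, which has index at most $p^k$. Theorem~\ref{thm:main} is proved.\qed

\section{Applications of Theorem~\ref{thm:main}}\label{sec:app}

\subsection{Implications for $p$-groups}
Let $N_p(k)$ be the largest $n$ for which some group of order $p^n$ has $a(G)\le p^k$. Its bilinear counterpart is
\[
T_p(k)=\max\{d+m:\ m+\alpha_{\F_p}(d,m)\le k\}.
\]

\begin{corollary}\label{cor:equiv}
For every prime $p$ and $k\ge2$,
\[
T_p(k)\le N_p(k)\le T_p(k)+O(k\log^6k).
\]
In particular, $N_p(k)\le k^2/4+O(k\log^6k)$.
\end{corollary}
\begin{proof}
Write an alternating map $\phi:\F_p^d\times\F_p^d\to\F_p^m$ as $\phi(u,v)=\beta(u,v)-\beta(v,u)$ with $\beta$ bilinear. The product $(u,y)(v,z)=(u+v,y+z+\beta(u,v))$ defines a group of order $p^{d+m}$. Its largest abelian subgroups have order $p^{m+\alpha(\phi)}$. This gives the first inequality.

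For the second, take $P$ from Theorem~\ref{thm:main}. Commutation on $P/Z(P)$ gives an alternating map $\phi$ with $d=\ell(P:Z(P))$ and $m=\ell(P')$. We have $m+\alpha(\phi)\le\ell(Z(P))+\alpha(\phi)\le k$. Hence $\ell(P)\le T_p(k)+k$.

Finally, if $\alpha=\alpha_{\F_p}(d,m)$ and $m+\alpha\le k$, then \eqref{eq:greedy} gives $d+m\le m\alpha+m+\alpha\le k^2/4+k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}(a)]
Let $a(G)=p^k$. We may assume $k\le2\sqrt n$. Corollary~\ref{cor:equiv} then gives $2\sqrt n\,k\ge k^2\ge4n-O(\sqrt n\log^6n)$.
\end{proof}

The Ramsey theorem of \cite{Qiao} also extends to all odd-order $p$-groups. Let $R_p(s,t)$ be the least $d$ such that every alternating bilinear map $\phi$ on $\F_p^d$ has a totally-isotropic $s$-space, or a $t$-space $W$ for which $\phi(W,W)$ spans $\binom t2$ dimensions. It is at most $st^4$ by \cite{Qiao}, and $O(st^2)$ by \cite{CY}.

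\begin{corollary}
There is a constant $C'$ with the following property. Let $p$ be odd, $s,t\ge2$, and $n\ge R_p(s,t)+C's\log^6s$. Then every group of order $p^n$ contains an abelian group of order $p^s$, or the relatively free group of class $2$ and exponent $p$ on $t$ generators.
\end{corollary}
\begin{proof}
If the first alternative fails, Theorem~\ref{thm:main} gives $P$ of class at most $2$ and exponent $p$ with $\ell(P:P')\ge R_p(s,t)$. Commutation on $P/P'$ has no totally-isotropic $s$-space, so there is a $t$-space $W$ as above. Lifts of a basis of $W$ generate a group of order at least $p^{t+\binom t2}$, which must be relatively free.
\end{proof}

\subsection{Implications for all finite groups}
In this subsection $G$ is any finite group with $a(G)\le a$, where $a\ge4$. Put $\Lambda=\log\log a$. By Pyber's theorem \cite{Pyb}, $\log|G|=O(\log^2a)$, so $\log\log|G|=O(\Lambda)$. We use the following two facts.
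\begin{enumerate}
\item[(N1)] A finite nilpotent group $X$ with $a(X)\le a^2$ has a subgroup of class at most $2$ and index at most $a(X)^{O(\Lambda^6)}$. This is Theorem~\ref{thm:main} applied to the non-abelian Sylow subgroups.
\item[(N2)] A nilpotent subgroup $Q$ of a quotient $G/R$ is the image of a nilpotent $N\le G$ whose order has the same prime divisors. Indeed, a minimal subgroup $N$ mapping onto $Q$ has $N\cap R\le\Phi(N)$.
\end{enumerate}
Our task is to bound the index of the Fitting subgroup. We need one lemma on coprime action and one on simple groups.

\begin{lemma}\label{lem:coprime}
Let $P\le G$ be a $p$-group, and let $K\le\Aut(P)$ be a nilpotent $p'$-group. Then $|K|\le a(P)^{O(\Lambda^6)}$.
\end{lemma}
\begin{proof}
We first show that $|K|\le a(P)^2$ if $K$ is abelian. By Thompson's critical subgroup theorem \cite[Theorem 5.3.11]{Gor}, $K$ acts faithfully on a characteristic subgroup $Q\le P$ with $Q/Z(Q)$ elementary abelian. Put $Z=Z(Q)$ and $K_0=C_K(Z)$. By coprime action, $K/K_0$ acts faithfully on $\Omega_1(Z)$, and $K_0$ acts faithfully on $Q/Z$. Both modules are completely reducible. An abelian group acts on an irreducible module $X$ through the multiplicative group of a field of order $|X|$. Hence $|K:K_0|\le|Z|$.

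Decompose $Q/Z$ into irreducible $K_0$-modules, and keep one summand for each kernel that occurs. Call these $X_1,\dots,X_s$. Then $|K_0|\le\prod_i|X_i|$. The commutator map $\phi$ on $Q/Z$ satisfies $\phi(gx,gy)=\phi(x,y)$ for $g\in K_0$. If $g$ is trivial on $X_i$ but not on $X_j$, then $\phi(X_i,X_j)=\phi(X_i,(g-1)X_j)=0$. So the $X_i$ are pairwise orthogonal.

Let $g$ generate the image of $K_0$ on $X_i$, and let $0\ne x\in X_i$. The field $E=\F_p[g+g^{-1}]$ has order at least $|X_i|^{1/2}$, and its elements are self-adjoint for $\phi$. We claim that $\phi(x,ex)=0$ for $e\in E$. For odd $p$ this follows from $\phi(x,ex)=\phi(ex,x)$. For $p=2$, write $e=f^2$ with $f\in E$, so that $\phi(x,ex)=\phi(fx,fx)=0$. Thus $Ex$ is totally isotropic. It follows that $a(P)\ge|Z|\prod_i|X_i|^{1/2}\ge|K|^{1/2}$.

For nilpotent $K$ we now know that $a(K)\le a(P)^2$. By (N1) we may assume that $K$ has class at most $2$. It acts faithfully and completely reducibly on $(P/\Phi(P))\otimes\overline{\F}_p$, which has dimension $d\le\log|G|$. Some set of at most $\log|Z(K)|$ irreducible constituents is jointly faithful on $Z(K)$, and hence on $K$. As $K$ has class at most $2$, the elements acting by scalars on a constituent of degree $e$ form a subgroup of index $e^2$. Therefore $|K:Z(K)|\le d^{2\log|Z(K)|}=|Z(K)|^{2\log d}$, and $|K|\le a(P)^{O(\Lambda)}$.
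\end{proof}

Call a non-abelian finite simple group \emph{large} if it is $A_n$ with $n\ge8$, or is classical with natural module of dimension at least $d_0$. Here $d_0$ is a sufficiently large absolute constant. Call the others \emph{small}.

\begin{lemma}\label{lem:simple}
There is a constant $c>0$ such that the following hold.
\begin{enumerate}
\item[(i)] A large simple group $T$ has a subgroup $Q$ of prime-power order in which every subgroup of class at most $2$ has index at least $|T|^{c/\log\log|T|}$.
\item[(ii)] A small simple group $T$ has two abelian subgroups of coprime orders, each order being at least $|T|^c$. One of the two is cyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A Sylow $2$-subgroup of $A_8\cong\mathrm{SL}_4(2)$ has class $3$. In $A_n$, let $Q$ be a direct product of $\lfloor n/8\rfloor$ copies of it. A subgroup of class at most $2$ has a proper projection to every factor, so its index is at least $2^{\lfloor n/8\rfloor}$.

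Let $T$ be classical with natural module $\F_q^d$, so $|T|\le q^{d^2}$. Put $e=\lfloor(d-2)/8\rfloor$. Then $T$ contains the group $Q$ of upper unitriangular $4\times4$ matrices over $\mathrm{M}_e(\F_q)$. This is clear in the linear case. In the other cases, $Q$ lies in a Levi factor of the stabiliser of a maximal totally singular subspace. A subgroup of index $m$ in $Q$ meets each of the three superdiagonal block subgroups with index at most $m$. If it has class at most $2$, then blocks $x,y,z$ from these three intersections satisfy $xyz=0$. So $m^{-3}\le\Pr[xyz=0]$ for independent uniform $x,y,z\in\mathrm{M}_e(\F_q)$. If $xyz=0$, then one factor has nullity at least $e/3$. A union bound over $j$-dimensional subspaces shows that a random matrix has nullity at least $j$ with probability at most $4q^{-j^2}$. Hence $m^3\ge q^{e^2/9}/12$, which suffices when $d_0$ is large.

(ii) By the classification, all but finitely many small groups are of Lie type over a large field $\F_q$, with $|T|\le q^{O(1)}$. For these, take the centre of a root subgroup, which has order at least $q$, and a cyclic subgroup of order $\Omega(q)$ in a maximally split torus. For the remaining groups, take two subgroups of distinct prime orders.
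\end{proof}

\begin{proposition}\label{prop:fit}
The Fitting subgroup $F$ of $G$ has index at most $a^{O(\Lambda^7)}$.
\end{proposition}
\begin{proof}
Write $O_p=O_p(G)$, so that $\prod_pa(O_p)\le a$. Let $S$ be the solvable radical of $G$.

We first bound $|S:F|$. Let $F_2/F$ be the Fitting subgroup of $S/F$. By (N2), $F_2=NF$ with $N$ nilpotent. Define a homomorphism $N\to\prod_p\Aut(O_p)$ by letting the $p'$-part of an element act on $O_p$. By Lemma~\ref{lem:coprime}, its image has order at most $a^{O(\Lambda^6)}$.

Its kernel lies in $F$. To see this, let $N_r$ be the Sylow $r$-subgroup of $N$. The $r$-elements of the kernel lie in the centraliser of $O_{r'}(F)$ in $N_rF\trianglelefteq G$. This centraliser is normal in $G$, and it is nilpotent because it has a central Hall $r'$-subgroup. So it lies in $F$, and $|F_2:F|\le a^{O(\Lambda^6)}$. The P\'alfy--Wolf bound \cite{Pal,Wol} implies $|X|\le|F(X)|^4$ for every finite solvable group $X$. Hence $|S:F|\le a^{O(\Lambda^6)}$.

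Now use bars for images in $\bar G=G/S$. The socle of $\bar G$ is a product $T_1\times\dots\times T_t$ of non-abelian simple groups. We divide the factors into three classes.

\emph{Large factors.} Let $Q$ be the product of the subgroups given by Lemma~\ref{lem:simple}(i). By (N2) and (N1), $Q$ has a subgroup of class at most $2$ and index at most $a^{O(\Lambda^6)}$. This subgroup lies in the product of its projections, each of which is proper. So there are $O(\Lambda^6\log a)$ large factors, and by Lemma~\ref{lem:simple}(i) the product of their orders is at most $a^{O(\Lambda^7)}$.

\emph{Small factors not contained in $\overline{C_G(O_p)}$ for some $p$.} Assign each of these to one such $p$, and let $T(p)$ be the product of the factors assigned to $p$. Normal subgroups of $T(p)$ are products of factors, so $T(p)\cap\overline{C_G(O_p)}=1$. By Lemma~\ref{lem:simple}(ii), $T(p)$ has an abelian $p'$-subgroup of order at least $|T(p)|^c$. Lift it to a nilpotent $p'$-subgroup $N\le G$. Then $C_N(O_p)\le S$, and Lemma~\ref{lem:coprime} gives $|T(p)|^c\le a(O_p)^{O(\Lambda^6)}$. Thus $\prod_p|T(p)|\le a^{O(\Lambda^6)}$.

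\emph{The remaining small factors.} Each is perfect and lies in every $\overline{C_G(O_p)}$. Taking iterated commutators shows that it lies in $\overline{C_G(F)}$. Since $C_S(F)=Z(F)$, the preimages of these factors in $C_G(F)$ are central extensions by $Z(F)$. By the three subgroups lemma, distinct preimages commute. Lifting generators of the cyclic subgroups in Lemma~\ref{lem:simple}(ii) therefore gives an abelian subgroup of $G$. So the product of the orders of these factors is at most $a^{1/c}$.

Altogether, $\prod_i|T_i|\le a^{O(\Lambda^7)}$ and $t=O(\Lambda^6\log a)$. The group $\bar G$ acts faithfully on its socle. Also $|\Aut(T_i)|\le|T_i|^2$, since finite simple groups are $2$-generated. Hence $|\bar G|\le t!\prod_i|T_i|^2\le a^{O(\Lambda^7)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}(b)]
The first assertion follows from Proposition~\ref{prop:fit} and (N1). For the second, write $a(O_p)=p^{k_p}$, so $\sum_pk_p\log p\le\log a$. Corollary~\ref{cor:equiv} and Proposition~\ref{prop:fit} give
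\[
\log|G|\le\sum_p\tfrac14k_p^2\log p+O(\Lambda^7\log a)\le\tfrac14\log^2a+O(\Lambda^7\log a).
\]
Take $a=\max\{a(G),4\}$, and solve for $\log a$ as in part (a).
\end{proof}

\subsection{Implications for Lie algebras}

\begin{proposition}\label{prop:lie}
Let $k\geq2$, and let $\mathfrak g$ be a finite-dimensional complex Lie algebra whose abelian subalgebras have dimension at most $k$. Then $\mathfrak g$ has a nilpotent subalgebra of class at most $2$ and codimension $O(k\log^6k)$.
\end{proposition}
\begin{proof}
Let $\mathfrak r$ be the radical of $\mathfrak g$, and $\mathfrak n$ the nilradical of $\mathfrak r$. A complex simple Lie algebra of dimension $d$ has an abelian subalgebra of dimension $\Omega(d)$. For the classical types, take the matrices supported on a suitable off-diagonal block; there are only five other types. Levi's theorem therefore gives $\dim\mathfrak g/\mathfrak r=O(k)$.

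Decompose $\mathfrak r$ under a Cartan subalgebra $\mathfrak h$ of $\mathfrak r$, and let $t$ be the dimension of the span of the roots. The ideal $\mathfrak n$ consists of the ad-nilpotent elements of $\mathfrak r$. It contains the root spaces of the non-zero roots, and the common kernel of the roots in $\mathfrak h$. So $\dim\mathfrak r/\mathfrak n\le t$.

Choose a real-linear map $f:\mathfrak h^*\to\mathbb R$ that vanishes on no non-zero root. After a change of sign, the roots with $f>0$ span a complex space of dimension at least $t/2$. Among the bases of this space consisting of such roots, choose one maximising the sum of the values of $f$. If $\mu\ne\nu$ belong to it, then $\mu+\nu$ is not a root, since otherwise it could replace $\mu$. So root vectors for the members of this basis commute, and $t\le2k$. Hence $\mathfrak n$ has codimension $O(k)$ in $\mathfrak g$.

Suppose that $\mathfrak n$ has no subalgebra of class at most $2$ and codimension at most $Ck\log^6k$, with $C$ as in Theorem~\ref{thm:main}. It also has no abelian subalgebra of dimension $k+1$. Fix a basis of $\mathfrak n$. In the standard affine charts of the Grassmannians, these two properties say that finitely many systems of polynomial equations have no complex solutions. By the Nullstellensatz, each system has a polynomial combination equal to $1$.

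Let $R\subset\C$ be the ring generated by the coefficients in these identities and the structure constants of $\mathfrak n$. As $R$ is finitely generated, it maps to a number field, and hence onto $\F_p$ for infinitely many primes $p$. Take such a prime $p>\dim\mathfrak n$. Reduction gives a nilpotent Lie algebra over $\F_p$ with the same two properties, because the identities persist. The Lazard correspondence \cite[Chapter 10]{Khu} turns it into a $p$-group, and matches subalgebras with subgroups of the same order and class. This group contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}(c)]
Let $\mathfrak p$ be the subalgebra given by Proposition~\ref{prop:lie}. Put $m=\dim[\mathfrak p,\mathfrak p]$ and $d=\dim\mathfrak p-m$. Then $m+\alpha_\C(d,m)\le k$. If $m\le1$, then $d\le2k$ by \eqref{eq:greedy}. If $m\ge2$, then \eqref{eq:bgh} gives $2d-1\le(m+2)(k-m)\le(k+2)^2/4$. Therefore
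\[
\dim\mathfrak g\le k^2/8+O(k\log^6k),
\]
and we solve for $k$ as in part (a).

Sharpness is known \cite{BGH,Mil1}. For $k\geq4$, take $m=\lfloor k/2\rfloor$ and $d=\lfloor(m+2)(k-m)/2\rfloor$. A map attaining \eqref{eq:bgh} defines a Lie algebra $\C^d\oplus\C^m$ of dimension at least $k^2/8$, whose abelian subalgebras have dimension at most $k$.
\end{proof}

\section{Discussions: Theorem~\ref{thm:main} as a reduction to a Tur\'an problem}\label{sec:disc}

\subsection{The remaining constant}
Ol'shanskii's examples and Corollary~\ref{cor:equiv} give
\[
\big(\tfrac18-o(1)\big)k^2\le N_p(k)\le\big(\tfrac14+o(1)\big)k^2.
\]
By the same corollary, closing this gap is equivalent to finding the asymptotics of $T_p(k)$. This is a question about $\alpha_{\F_p}(d,m)$ with $d$ of order $m^2$. In particular, groups of class greater than $2$ cannot improve Ol'shanskii's constant unless groups of class $2$ already do.

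Any improvement of $\frac14$ must use some property of the field $\F_p$, because \eqref{eq:greedy} is sharp over other fields of every characteristic. The example is a linear version of Tur\'an's disjoint union of cliques.

\begin{proposition}
Let $\F$ be a field, $1\le j\le s$, and $\mathbb K=\F(t_1,\dots,t_s)$. For $d=2^s$ and $m=2^j-1$, we have $\alpha_{\mathbb K}(d,m)=d/(m+1)$.
\end{proposition}
\begin{proof}
Let $V=\F(u_1,\dots,u_s)$ with $u_i^2=t_i$. Identify $\{0,1\}^s$ with $\F_2^s$, and write $x=\sum_ax_a$ according to the decomposition $V=\bigoplus_{a\in\F_2^s}\mathbb Ku^a$. Under the lexicographic monomial valuation $V^\times\to\Z^s$, a non-zero $x_a$ has value congruent to $a$ modulo $2$. So each $x\ne0$ has a unique component of least value. Call its index the \emph{leading index} of $x$.

Fix a subgroup $B\le\F_2^s$ of order $2^j$ and a total order on $\F_2^s$. For $0\ne c\in B$, define an alternating $\mathbb K$-bilinear form by
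\[
\phi_c(x,y)=u^{-c}\sum_{a<b,\ a+b=c}(x_ay_b-x_by_a).
\]
If the leading indices of $x$ and $y$ differ by $c$, then exactly one product in this sum has least value, so $\phi_c(x,y)\ne0$. Let $W$ be totally isotropic for all $m$ forms. The leading indices of its non-zero vectors then include at most one element of each coset of $B$. Projection to these coordinates is injective on $W$. Hence $\dim W\le2^{s-j}$, and \eqref{eq:greedy} gives equality.
\end{proof}

\subsection{The logarithmic factors}
We have not tried to optimise the exponents $6$ and $7$. For arbitrary finite groups, the exponent in the index bound cannot be less than $1$. Indeed, nilpotent subgroups of $S_n$ have order at most $2^{n-1}$ \cite{Dix}, so with $a=2^n$ their index is $a^{\Omega(\log\log a)}$.

For $p$-groups, we do not know whether Theorem~\ref{thm:main} holds with index $p^{O(k)}$. If it does, then every finite $p$-group $G$ has an abelian section of order $|G|^{\Omega(1)}$, which would answer a question of Pyber \cite{Pyb,EbS}.

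\end{document}
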